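\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}

\title{\textbf{The classical KAM theorem under the optimal non-degeneracy condition, and a question of Herman}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the real-analytic integrable Hamiltonians $h$ for which the torus $\{p=0\}$, with Bruno-R\"ussmann frequency $\omega$, persists in every real-analytic system $h+\epsilon f$. The condition, which is necessary and sufficient, is that no analytic deformation of $h(p)-\omega\cdot p$ removes its critical point at the origin. From three degrees of freedom on, it can hold when the frequency map has degree zero. From four degrees of freedom on, it can hold even when $h(p)-\omega\cdot p$ has an algebraically isolated critical point and is topologically equivalent to a linear function. This answers a question of Herman in the negative in every dimension $n\geq 4$.
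\end{abstract}

\section{Introduction}

This paper is concerned with real-analytic Hamiltonians
\[ H(p,q)=h(p)+\epsilon f(p,q), \quad (p,q)\in\R^n\times\T^n, \quad \T^n=\R^n/\Z^n, \quad n\geq 2, \]
and with their vector fields $X_H=(-\partial_qH,\partial_pH)$. For $\epsilon=0$, the torus $\{0\}\times\T^n$ is invariant and carries the linear flow of frequency $\omega=\nabla h(0)$. We ask for which $h$ this torus survives, with the same frequency, whatever $f$ may be.

\subsection{Kolmogorov's condition}

The classical sufficient condition is $\det\nabla^2h(0)\neq0$. It is due to Kolmogorov \cite{Kol54} for Diophantine $\omega$, and the arithmetic assumption was later relaxed by R\"ussmann \cite{Rus01}. Our starting point is the form given to this result by Bounemoura and Fischler \cite[Theorem 2.1]{BF14}: the torus persists if $\nabla^2h(0)$ is invertible and $\omega$ is a Bruno-R\"ussmann vector. We keep their arithmetic assumption (see \cite{AC24} for a weaker one in a related problem) and deal with the assumption on $h$.

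\subsection{Weaker conditions}

R\"ussmann's non-degeneracy condition \cite{Rus01} yields many invariant tori, but does not allow their frequencies to be prescribed. For a prescribed Diophantine frequency, Xu and You \cite{XY10} showed that it suffices for $\nabla h$ to have non-zero Brouwer degree at $\omega$; see also \cite{XL15} and \cite{DLZ22}. The degree does not take into account that the frequency map is a gradient. This fact is exploited by Gonz\'alez-Enr\'iquez, Haro and de la Llave \cite{GHL14}, who describe the tori of a given Diophantine frequency as the critical points of a potential, and classify their bifurcations by singularity theory.

\subsection{A question of Herman}\label{sHerman}

One is thus led to ask which critical points can be removed by a deformation. As reported by Teissier \cite{Tei23}, Herman asked the following in the early 1990s. If the family of hypersurfaces $g=\lambda$ is topologically trivial near $0\in\R^n$ for small $|\lambda|$, is there an unfolding $g_t$ of $g$ which has no critical point in a fixed neighborhood of $0$ for small $t\neq0$? Teissier \cite{Tei} outlined an approach to a positive answer for algebraically isolated singularities, without claiming a complete proof. The case $n=2$ was treated by Gusein-Zade \cite{GZ97}.

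\subsection{Approach via unavoidable critical points}

We prove two results. The first (Theorem~\ref{thm1}) replaces Kolmogorov's condition by one which is necessary and sufficient. Sufficiency rests on the potential of \cite{GHL14}, which we construct for Bruno-R\"ussmann frequencies. For necessity, perturbations $f(p)$ only produce deformations of $h$ which are linear in $\epsilon$. We show that one function $f$, depending on a single angle, can reproduce any deformation to any finite order.

The second result (Theorem~\ref{thm2}) is that for $n\geq4$ a torus can persist for no topological reason at all. The mechanism is algebraic. We use a singularity modelled on a surface with very many nodes. Removing the critical point would require a polynomial of lower degree with prescribed signs at these nodes, and we choose the signs so that this is impossible.

\section{Statements}

\subsection{Setting}

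Let $h$ be real-analytic near $0\in\R^n$, and put
\[ \omega=\nabla h(0), \qquad g(p)=h(p)-\omega\cdot p, \]
so that $0$ is a critical point of $g$. We write $\partial_\omega=\omega\cdot\partial_\theta$, we denote by $|\,.\,|$ the supremum norm, and we let
\[ D_{r,s}=\{p\in\C^n \mid |p|<r\}\times\{q\in\C^n/\Z^n \mid |\mathrm{Im}\,q|<s\}. \]
We say that the torus $\{p=0\}$ \emph{persists} if the conclusion of \cite[Theorem 2.1]{BF14} holds for every $f$ real-analytic near $\{0\}\times\T^n$. That is, for all small $\epsilon>0$ there is a real-analytic embedding $\Theta_\epsilon:\T^n\to\R^n\times\T^n$ with $X_H\circ\Theta_\epsilon=\partial_\omega\Theta_\epsilon$, and $\Theta_\epsilon(\theta)\to(0,\theta)$ uniformly as $\epsilon\to0$.

\subsection{The two conditions}

Let $\Psi(Q)=\max\{|k\cdot\omega|^{-1} \mid k\in\Z^n,\ 0<|k|_1\leq Q\}$. The Bruno-R\"ussmann condition requires that $\omega$ be non-resonant and that
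\begin{equation}\label{BR}
\int_1^{+\infty}Q^{-2}\ln\Psi(Q)\,dQ<+\infty. \tag{BR}
\end{equation}

A \emph{deformation} of $g$ is a function $g_t(p)$, real-analytic in $(p,t)$ near $(0,0)$, with $g_0=g$. We call the critical point $0$ \emph{unavoidable} if, for every deformation and all small $t>0$, the function $g_t$ has a real critical point $p_t$, with $p_t\to0$ as $t\to0$. The critical point is not assumed to be isolated.

\subsection{KAM theorem with the optimal condition}

\begin{theorem}\label{thm1}
Assume that $\omega$ satisfies~\eqref{BR}. Then the torus $\{p=0\}$ persists if and only if $0$ is an unavoidable critical point of $g$. More precisely:
\begin{itemize}
\item[(i)] If $0$ is unavoidable, then for each $f$ one can choose $\Theta_\epsilon(\theta)$ analytic in $(\theta,\epsilon^{1/k})$, for some integer $k\geq1$.
\item[(ii)] If it is not, there are $\delta>0$ and a real-analytic $f=f(p,q_1)$ such that, for all small $\epsilon>0$, no orbit of $h+\epsilon f$ contained in $\{|p|\leq\delta\}$ has rotation vector $\omega$.
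\end{itemize}
\end{theorem}

Suppose that the critical point is isolated, and let $L^-$ be the intersection of $\{g\leq g(0)\}$ with a small sphere centered at $0$. The critical groups of $g$ at $0$ are the reduced homology groups $\tilde H_{*-1}(L^-)$, and the local degree of $\nabla g$ is $1-\chi(L^-)$. If some critical group is non-zero, every function $C^2$-close to $g$ has a critical point close to $0$, by continuation of the Conley index of the gradient flow (\cite{Con78}, \cite[Chapter I]{Cha93}). This gives an explicit criterion.

\begin{corollary}\label{cor}
If $\omega$ satisfies~\eqref{BR}, the critical point $0$ is isolated, and $L^-$ does not have the homology of a point, then the torus persists.
\end{corollary}

This contains the case of non-zero local degree, and is strictly more general for $n\geq3$. For instance, take $g=p_3(p_3^2-p_1^2-p_2^2)$, adding squares of the other variables if $n>3$. For $n=3$, the set $L^-$ is the disjoint union of a disc and an annulus, so the degree is zero and the torus persists. Note that $\nabla g+t(-p_2,p_1,1)$ has no zero for $t>0$, so the gradient structure is essential here.

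For $n=2$, the theorem of \cite{GZ97} states that an algebraically isolated critical point (one of finite Milnor number) of degree zero has a deformation without real critical points. In that case, therefore, the torus persists exactly when the degree is non-zero. We do not use this result below.

\subsection{Persistence is not a topological property}

One would like the condition of Corollary~\ref{cor} to be necessary. It is not, and no other topological condition can replace it.

\begin{theorem}\label{thm2}
For every $n\geq4$ there is a real polynomial $g$ on $\R^n$, with an algebraically isolated critical point at $0$, such that:
\begin{itemize}
\item[(i)] $g$ is the first component of a local homeomorphism of $(\R^n,0)$;
\item[(ii)] given a ball centered at $0$, every smooth function sufficiently $C^\infty$-close to $g$ on this ball has a critical point in it.
\end{itemize}
In particular $0$ is unavoidable, and Herman's question has a negative answer.
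\end{theorem}

So for every $\omega$ satisfying~\eqref{BR}, the torus persists for $h=\omega\cdot p+g$. It does not persist for $h=\omega\cdot p+p_1^3+p_2^2+\cdots+p_n^2$, although the two singularities are topologically equivalent. Theorem~\ref{thm1} holds for all $n$, but for $n=3$ we have not been able to decide whether its condition reduces, for isolated critical points, to that of Corollary~\ref{cor}.

\subsection{KAM theorem with a potential}

The arithmetic condition enters only through the following statement, in which $h$ may be arbitrarily degenerate.

\begin{theorem}\label{thm3}
Let $\omega$ satisfy~\eqref{BR}, let $h$ be holomorphic and bounded for $|p|<\rho$, and let $s>0$. There are $\epsilon_0,C_0>0$ with the following property. For every real-analytic $f$ with $|f|\leq1$ on $D_{\rho,s}$, there are a function $g_\epsilon(a)$, holomorphic for $|a|<\rho/8$, $|\epsilon|<\epsilon_0$ and real for real arguments, and a real-analytic family of embeddings $\Theta_{a,\epsilon}:\T^n\to\R^n\times\T^n$, such that
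\[ |g_\epsilon-g|\leq C_0|\epsilon|, \qquad \Theta_{a,0}(\theta)=(a,\theta), \qquad X_H\circ\Theta_{a,\epsilon}=\partial_\omega\Theta_{a,\epsilon}+(0,\nabla g_\epsilon(a)). \]
\end{theorem}

By the first estimate, in Corollary~\ref{cor} and Theorem~\ref{thm2} the threshold on $\epsilon$ depends on $f$ only through its supremum on a fixed complex domain.

\section{Proof of Theorem~\ref{thm1} assuming Theorem~\ref{thm3}}

For a deformation $g_t$, consider the semi-analytic set $\{(p,t)\mid t>0,\ \nabla g_t(p)=0\}$. If $(0,0)$ lies in its closure, the curve selection lemma provides critical points $p_t\to0$ which are analytic in $t^{1/k}$ for some $k$. Otherwise, \L ojasiewicz's inequality provides $\delta_0>0$ and an integer $M\geq1$ such that
\begin{equation}\label{loj}
|\nabla g_t(p)|\geq t^M \quad \text{for } |p|\leq\delta_0 \text{ and all small } t>0.
\end{equation}

\begin{proof}[Proof of (i)]
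After rescaling $\epsilon$, we may assume $|f|\leq 1$ on some $D_{\rho,s}$. The function $g_\epsilon$ of Theorem~\ref{thm3} is a deformation of $g$, so the first alternative holds for it. Take $\Theta_\epsilon=\Theta_{p_\epsilon,\epsilon}$.
\end{proof}

\begin{proof}[Proof of (ii)]
Choose a deformation satisfying~\eqref{loj}, and let $h_t=g_t+\omega\cdot p$. Write $p=(p_1,p')$. Since $\omega_1\neq0$, the equation $h_t(p_1,p')=E$ has an analytic solution
\[ p_1=\sum_{m\geq0}t^mA_m(E,p') \]
for $(E,p')$ near $z_0=(h(0),0)$, and $\partial_EA_0\neq0$.

\medskip
\textit{1. The action of the perturbed system.} We look for $f$ in the form $f(p,q)=F(h(p),p',q_1)$. On the level $H=E$ we then have $p_1=\pi_\epsilon(E,p',q_1):=A_0(y,p')$, where $y$ solves $y+\epsilon F(y,p',q_1)=E$. By Lagrange's inversion formula,
\begin{equation}\label{lag}
J_\epsilon(E,p'):=\int_\T\pi_\epsilon\,dq_1=A_0+\sum_{m\geq1}\frac{(-\epsilon)^m}{m!}\,\partial_E^{m-1}\big(\mu_m\,\partial_EA_0\big),
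\end{equation}
where $\mu_m(E,p')=\int_\T F(E,p',q_1)^m\,dq_1$.

\medskip
\textit{2. Choice of the moments.} We want the coefficient of $\epsilon^m$ in~\eqref{lag} to be $A_m$ for $1\leq m\leq M$. For $m=1$ this determines $\mu_1$. Put $F_0(q_1)=\mu_1(z_0)+\cos2\pi q_1$. For $m\geq2$, the equation for $\mu_m$ is solved by integrating $m-1$ times in $E$, and the value $\mu_m(z_0)$ is free. We take $\mu_m(z_0)=\int_\T F_0^m$.

It remains to find $F$ with these moments. The Jacobian matrix at $0$ of
\[ (c_0,\dots,c_{M-1})\longmapsto\Big(\int_\T\big(F_0+\textstyle\sum_jc_jF_0^j\big)^m\Big)_{1\leq m\leq M} \]
is $\big(m\int_\T F_0^{m-1+j}\big)_{m,j}$. Up to the factors $m$, it is the Gram matrix of the independent functions $1,F_0,\dots,F_0^{M-1}$, so it is invertible. The inverse function theorem gives analytic functions $c_j(E,p')$ such that $F=F_0+\sum_jc_jF_0^j$ has the moments $\mu_1,\dots,\mu_M$.

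\medskip
\textit{3. Rotation vectors.} Define $\tilde h_\epsilon(a)$ for small $(a,\epsilon)$ by $J_\epsilon(\tilde h_\epsilon(a),a')=a_1$. It is analytic in $(a,\epsilon)$, and $\tilde h_\epsilon=h_\epsilon+O(\epsilon^{M+1})$ by Step 2. By~\eqref{loj}, $\nabla\tilde h_\epsilon\neq\omega$ on a fixed neighborhood of $0$, for all small $\epsilon>0$.

Along an orbit contained in $\{|p|\leq\delta\}$, with $\delta$ small, $E$ and $p'$ are constant. Differentiating $H(\pi_\epsilon,p',q_1)=E$ gives $\dot q=(1,-\partial_{p'}\pi_\epsilon)/\partial_E\pi_\epsilon$. Integrating over one turn of $q_1$, we find that the rotation vector is
\[ (1,-\partial_{p'}J_\epsilon)/\partial_EJ_\epsilon=\nabla\tilde h_\epsilon(J_\epsilon,p')\neq\omega. \]
This proves (ii). The orbits on a torus $\Theta_\epsilon$ uniformly close to $\theta\mapsto(0,\theta)$ would have rotation vector $\omega$, so the torus does not persist.
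\end{proof}

\section{Proof of Theorem~\ref{thm3}}

We use a counter-term, as in \cite{Mos67}, and the slowly converging scheme of \cite{Rus01} and \cite{BF14}, in the framework of \cite{Pos01}. The method is not new. We give the proof because we need holomorphic dependence on additional parameters, which is not stated in \cite{BF14}; for Diophantine frequencies, see \cite{GvS26}.

In \S\ref{s41} and \S\ref{s42}, all functions depend holomorphically on a parameter $z$ in an open subset of some $\C^k$, with uniform bounds, and are real for real arguments. The letter $C$ denotes constants depending only on $n$. We put $B_b=\{\mu\in\C^n\mid|\mu|<b\}$ and $\Delta(Q)=Q^{n+1}\Psi(Q)$.

\subsection{KAM step}\label{s41}

\begin{proposition}\label{step}
There are $\eta,c\in(0,1/8)$, depending only on $n$, with the following property. Let $H=e(\mu)+(\omega+\mu)\cdot I+P(I,\theta,\mu)$ be holomorphic on $D_{r,s}\times B_b$, with $|P|\leq\varepsilon$. Assume that $0<\sigma<s$, $Q\geq1$ and
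\[ \delta:=\varepsilon/(rb)\leq c, \qquad b\Delta(Q)\leq c, \qquad Q\sigma\geq1/c. \]
Then there is a holomorphic map
\[ \mathcal F=(\Phi(I,\theta,\mu),\varphi(\mu)):D_{\eta r,s-\sigma}\times B_{b/4}\to D_{2\eta r,s-\sigma/2}\times B_{b/2} \]
such that $H\circ\mathcal F$ has the same form as $H$, with $|P^+|\leq\eta\varepsilon/8$. For fixed $\mu$, the map $\Phi$ is symplectic and its angular component does not depend on $I$. With $W=\mathrm{Diag}(r^{-1}\mathrm{Id},\sigma^{-1}\mathrm{Id},b^{-1}\mathrm{Id})$,
\[ |W(\mathcal F-\mathrm{Id})|\leq C\delta, \qquad |W(D\mathcal F-\mathrm{Id})W^{-1}|\leq C\delta. \]
If $P=O(|I|^2)$, then $\mathcal F=\mathrm{Id}$.
\end{proposition}

\begin{proof}
Take a Jackson kernel on $\T^n$: a non-negative trigonometric polynomial of mean one, with spectrum in $\{|k|_1\leq Q\}$ and first absolute moment at most $C/Q$. Let $R$ be its convolution with $P(0,\theta,\mu)+\partial_IP(0,\theta,\mu)\cdot I$. By Cauchy's estimates, $|R|\leq C\varepsilon$ on $D_{r,s}$ and
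\[ |P-R|\leq C\big(\eta^2+(Q\sigma)^{-1}\big)\varepsilon \quad\text{on } D_{2\eta r,s-\sigma/2}. \]
Let $[R]$ be the mean of $R$ in $\theta$, and let $F$ be the zero-mean solution of $\partial_\omega F=R-[R]$. It is affine in $I$. Summing over its Fourier modes,
\[ |F|\leq CQ^n\Psi(Q)\varepsilon\leq C\sigma\Delta(Q)\varepsilon\leq Cc\,\delta r\sigma \quad\text{on } D_{r,s}. \]
Hence, for $0\leq t\leq1$, the flow $X_F^t$ is defined on $D_{r/4,s-3\sigma/4}$ and moves $I$ and $\theta$ by at most $C\delta r$ and $C\delta\sigma$. If $c$ is small compared to $\eta$, it sends $D_{\eta r,s-\sigma}$ into $D_{2\eta r,s-\sigma/2}$. We have $H\circ X_F^1=e+(\omega+\mu)\cdot I+[R]+P^+$, with
\[ P^+=(P-R)\circ X_F^1+(R\circ X_F^1-R)-\int_0^1\Big(\partial_\omega F\circ X_F^t-\partial_\omega F+(\mu\cdot\partial_\theta F)\circ X_F^t\Big)dt. \]
Since $|\mu\cdot\partial_\theta F|\leq Cb\Delta(Q)\varepsilon$, we get $|P^+|\leq C(\eta^2+c)\varepsilon$. This is at most $\eta\varepsilon/8$ if $\eta$, and then $c$, are chosen small.

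Finally, $[R]=e_1(\mu)+\nu(\mu)\cdot I$ with $|\nu|\leq C\delta b$. By the contraction principle, $\mu\mapsto\mu+\nu(\mu)$ has a holomorphic inverse $\varphi:B_{b/4}\to B_{b/2}$. Let $\Phi$ be $X_F^1$ taken at the parameter $\varphi(\mu)$. The bounds on $D\mathcal F$ follow from Cauchy's estimates. If $P=O(|I|^2)$, then $R=0$. Every operation above preserves reality and holomorphy in $z$.
\end{proof}

\subsection{Iterations and convergence}\label{s42}

\begin{proposition}\label{iter}
Let $\omega$ satisfy~\eqref{BR} and let $s>0$. There is $\gamma>0$ such that, if $r>0$ and $|P(I,\theta)|\leq\gamma r$ on $D_{r,s}$, then there are $\mu_*\in\C^n$ and a holomorphic map $K(\theta)=(U(\theta),\theta+V(\theta))$ from $\{|\mathrm{Im}\,\theta|<s/2\}$ to $D_{r,s}$ with
\[ X_{(\omega+\mu_*)\cdot I+P}\circ K=\partial_\omega K, \qquad |\partial_\theta V|\leq1/2. \]
Both $\mu_*$ and $K$ are holomorphic in $z$ and real for real arguments. For those $z$ such that $P=O(|I|^2)$, we have $\mu_*=0$ and $U=V=0$.
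\end{proposition}

\begin{proof}
For $b>0$ small, let $b_i=4^{-i}b$, let $Q_i$ be the largest power of $2$ with $b_i\Delta(Q_i)\leq c$, and let $\sigma_i=1/(cQ_i)$. At most $1+\log_4(\Delta(2^{j+1})/\Delta(1))$ indices $i$ have $Q_i=2^j$, and $Q_0\to\infty$ as $b\to0$. So by~\eqref{BR} we can fix $b$ such that $\sum_i\sigma_i\leq s/2$. Put $\gamma=\delta_0b$, where $\delta_0\leq c$ is small, and
\[ r_i=\eta^ir, \quad \varepsilon_i=(\eta/8)^i\gamma r, \quad s_i=s-\sum_{l<i}\sigma_l, \quad \delta_i=\varepsilon_i/(r_ib_i)=2^{-i}\delta_0. \]
Proposition~\ref{step} then applies indefinitely, starting from $(\omega+\mu)\cdot I+P$. It yields maps $\mathcal F_i$, weights $W_i$ and remainders $P_i$. Let $\mathcal F^i=(\Phi^i,\varphi^i)=\mathcal F_0\circ\cdots\circ\mathcal F_{i-1}$. Since $|W_lW_{l+1}^{-1}|\leq1$, the chain rule and the mean value theorem give
\[ |W_0\,D\mathcal F^i\,W_i^{-1}|\leq\prod_l(1+C\delta_l)\leq C, \qquad |W_0(\mathcal F^{i+1}-\mathcal F^i)|\leq C\delta_i. \]
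So $\mathcal F^i(0,\theta,0)$ converges to some $(K(\theta),\mu_*)$, uniformly in $z$ and in $|\mathrm{Im}\,\theta|<s/2$. The matrix $\mathrm{Id}+\partial_\theta V$ is a limit of products of matrices $\mathrm{Id}+O(\delta_l)$, so $|\partial_\theta V|\leq1/2$ for small $\delta_0$.

At $I=0$ and $\mu=0$, we have
\[ X_{(\omega+\varphi^i(0))\cdot I+P}\circ\Phi^i-\partial_\omega\Phi^i=D\Phi^i\,X_{P_i}. \]
In the norm weighted by $W_0$, the right-hand side is at most $C\varepsilon_i/(r_i\sigma_i)\leq C\delta_ib_iQ_i$. This tends to zero because $b_iQ_i$ is bounded, and the equation for $K$ follows.
\end{proof}

\subsection{The potential}

\begin{proof}[Proof of Theorem~\ref{thm3}]
For $z=(p_0,\epsilon)$ with $|p_0|<\rho/2$, let
\[ P(I,\theta)=h(p_0+I)-h(p_0)-\nabla h(p_0)\cdot I+\epsilon f(p_0+I,\theta). \]
If $r$ is small and $|\epsilon|<\epsilon_0=\gamma r/2$, then $|P|\leq\gamma r$ on $D_{r,s}$, and Proposition~\ref{iter} applies. The torus $(p(\theta),q(\theta))=(p_0+U(\theta),\theta+V(\theta))$ satisfies
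\[ \partial_\omega p=-\partial_qH(p,q), \qquad \partial_\omega q=\partial_pH(p,q)-\lambda, \qquad \lambda=\nabla h(p_0)-\omega-\mu_*. \]
Its mean action $a=\int_{\T^n}p\,d\theta$ satisfies $|a-p_0|\leq r$. For $r$ small, we may therefore express $p_0$ as a holomorphic function of $(a,\epsilon)$ for $|a|<\rho/8$. Call the resulting torus $\Theta_{a,\epsilon}$, and evaluate Percival's functional \cite{Per79} on it:
\[ g_\epsilon(a)=\int_{\T^n}\big(H(p,q)-p\cdot\partial_\omega q\big)\,d\theta. \]
An integration by parts gives
\[ \partial_{a_j}g_\epsilon=\int_{\T^n}\Big((\partial_pH-\partial_\omega q)\cdot\partial_{a_j}p+(\partial_qH+\partial_\omega p)\cdot\partial_{a_j}q\Big)d\theta=\lambda\cdot\partial_{a_j}a=\lambda_j. \]
For $\epsilon=0$ we have $P=O(|I|^2)$, so $\Theta_{a,0}(\theta)=(a,\theta)$ and $g_0=g$. Since $g_\epsilon$ is bounded independently of $f$, Schwarz's lemma gives $|g_\epsilon-g|\leq C_0|\epsilon|$.
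\end{proof}

\section{Proof of Theorem~\ref{thm2}}

It is enough to treat $n=4$. Indeed, adding $p_5^2+\cdots+p_n^2$ preserves (i) and the Milnor number. It also preserves (ii), because the new variables can be eliminated from the critical point equations by the implicit function theorem.

We use coordinates $(x,w)\in\R^3\times\R$. We give weight $1$ to each $x_i$ and weight $2$ to $w$, and we write $\delta_t(x,w)=(tx,t^2w)$. A weighted homogeneous polynomial $M$ of weight $e$ is determined by $M(X,1)$, which has degree at most $e$ and the parity of $e$. Unless otherwise stated, $\{i,j,l\}=\{1,2,3\}$.

\subsection{A nodal surface and a spanning tree}\label{s51}

Fix $N=252$ and $d=2N=504$. Let $T=T_N$ be the Chebyshev polynomial, and put
\[ \phi(X)=T(X_1)^2+T(X_2)^2+T(X_3)^2-1, \qquad G(x,w)=w^N\phi(x/\sqrt w). \]
The surface $\phi=0$ is a Chmutov surface (see \cite{AGV88}), and $G$ is a polynomial of weight $d$. We have $2w^{N/2}T(x_i/\sqrt w)=\sum_\pm(x_i\pm\sqrt{x_i^2-w})^N$ and $N$ is even, so $G>0$ on $\{w\leq0\}\setminus\{0\}$. Also, $\phi>0$ outside $[-1,1]^3$.

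The function $\phi$ is Morse. Its critical points are the points $(\cos(\pi m_i/d))_i$ with $m\in\{1,\dots,d-1\}^3$. The index is the number of even $m_i$, and the critical value is the index minus one. We call \emph{vertices} the minima, and \emph{nodes} the critical points of index one. A node has \emph{type} $i$ if $m_i$ is even. We view it as the edge joining the vertices $m\pm e_i$, which are the two ends of its descending manifold. This makes the vertices and nodes into a cubic grid graph. The set of nodes is invariant under $X\mapsto-X$.

Given a spanning tree of this graph, put $\sigma_P=-1$ if the node $P$ is an edge of the tree, and $\sigma_P=1$ otherwise.

\begin{proposition}\label{tree}
There is a spanning tree with the following property. If $L$ is an even or odd real polynomial on $\R^3$, of degree less than $d$, and $\sigma_PL(P)\geq0$ at every node $P$, then $L$ vanishes at every node.

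Moreover, the even (respectively odd) polynomials of degree less than $d$ which vanish at every node form a space of dimension at most $1$ (respectively $7$), whose non-zero elements have degree $d-2$ (respectively $d-1$).
\end{proposition}

This follows from Lemmas~\ref{A1} and~\ref{A2}. We fix such a tree.

Let $F$ be a smooth function, and let $t>0$ be such that $X\mapsto t^{-d}F(tX,t^2)$ is sufficiently $C^2$-close to $\phi$ on $[-2,2]^3$. This function has a unique critical point $X_P(t)$ near each node $P$. We define the \emph{nodal values} of $F$ by
\[ v_P^F(t)=F(tX_P(t),t^2). \]
At the point $(tX_P(t),t^2)$ we have $\partial_xF=0$ and $(v^F_P)'(t)=2t\,\partial_wF$. So this point is critical for $F$ if and only if $(v_P^F)'(t)=0$.

Suppose that $F_1,F_2$ are polynomials whose component of highest weight is $G$, and that the component of highest weight of $F_1-F_2$ is $M$, of weight $e$. Then
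\begin{equation}\label{var}
v_P^{F_1}(t)-v_P^{F_2}(t)=t^eM(P,1)+O(t^{e-1}), \quad t\to+\infty.
\end{equation}
Indeed, along the segment from $F_2$ to $F_1$, the derivative of the nodal value is $F_1-F_2$ evaluated at $(tX_P(t),t^2)$, and $X_P(t)=P+O(1/t)$.

\subsection{The singularity}\label{s52}

Choose a polynomial on $\R^3$ which equals $\sigma_P$ at each node $P$. Let $r_0$ and $r_1$ be its even and odd parts, and let $D\geq d+2$ be an even integer larger than its degree. We define
\[ g=G+w^{D/2}r_0(x/\sqrt w)+w^{(D+1)/2}r_1(x/\sqrt w)+\lambda\big(x_1^{D+2}+x_2^{D+2}+x_3^{D+2}+w^{D+2}\big). \]
This is a polynomial. The last bracket has finite Milnor number, so by semicontinuity the same is true of $g$ for large $\lambda$. We fix such a $\lambda$. As $t\to0$, the nodal values of $g$ are analytic in $t$, and
\[ v_P^g(t)=t^Dr_0(P)+t^{D+1}r_1(P)+O(t^{D+2}). \]
Here $r_0(P)=(\sigma_P+\sigma_{-P})/2$ and $r_1(P)=(\sigma_P-\sigma_{-P})/2$, so one of them is $\sigma_P$ and the other is zero. Therefore
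\begin{equation}\label{signs}
\sigma_P\,v_P^g(t)>0, \qquad \sigma_P\,(v_P^g)'(t)>0 \qquad \text{for small } t>0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm2} (i)]
Let $\Sigma\subset\R^4\setminus\{0\}$ be a smooth sphere which contains $[-2,2]^3\times\{1\}$ and meets each orbit of $(\delta_t)_{t>0}$ in $\R^4\setminus\{0\}$ once, transversally. For $z\in\Sigma$ put $g(t,z)=g(\delta_tz)=t^d(G(z)+O(t))$.

The only critical points of $G|_\Sigma$ on its zero level are the nodes. So for small $t$, a critical point of $g(t,\cdot)$ is either some $(X_P(t),1)$, or a point where $|G|$ is bounded below. In both cases $g\,\partial_tg>0$ there, by~\eqref{signs} in the first case.

By Morse theory and~\eqref{signs}, the set $\{g(t,\cdot)\leq0\}$ consists of one $3$-ball for each vertex and one $1$-handle for each edge of the tree. It is therefore a smooth $3$-ball, and Lemma~\ref{A3} applies.
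\end{proof}

\subsection{Deformations which keep all the nodes}

The maps $u(x,w)=(x+a,\,w+b\cdot x+c)$, with $a,b\in\R^3$ and $c\in\R$, form a group $\mathcal U$. The tangent space to the orbit of $G$ is
\[ E=\mathrm{Span}\big(\partial_{x_i}G,\ x_i\partial_wG,\ \partial_wG\big). \]
The first six generators have weight $d-1$ and the last has weight $d-2$. All of them vanish at the points $(P,1)$. Proposition~\ref{tree} leaves room for one more direction of weight $d-1$, and this direction does occur. The formulas below come from the folding polynomials \cite{HW88} of the root system $D_4$.

\begin{lemma}\label{sharp}
There is a polynomial $G^\sharp=G+L^\sharp+\cdots$, where $L^\sharp$ has weight $d-1$ and the dots have lower weight, such that:
\begin{itemize}
\item[(a)] all nodal values of $G^\sharp$ vanish for large $t$;
\item[(b)] $L^\sharp$ and the seven generators of $E$ are linearly independent;
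\item[(c)] $G^\sharp$ has a non-degenerate real critical point.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\zeta_1,\dots,\zeta_4$ be the roots of
\[ \Pi(\zeta)=(\zeta^2-1)(\zeta^2-2x_1\zeta+w+1)+x_2^2+x_3^2-2x_2x_3\zeta, \]
and define the polynomial $G^\sharp(x,w)$ by
\[ 4^{N-1}G^\sharp=\tfrac14\Big(\sum_kT(\zeta_k)\Big)^2+\prod_kT(\zeta_k). \]
Take $(x,w)=(tX,t^2)$ with $X_i=\cos\theta_i$, and let $t\to\infty$. Two roots are equivalent to $te^{\pm\mathrm i\theta_1}$, and the other two tend to $\cos(\theta_2\pm\theta_3)$. Since $\cos(\alpha+\beta)\cos(\alpha-\beta)=\cos^2\alpha+\cos^2\beta-1$, we get $t^{-d}G^\sharp\to\phi(X)$. So the component of highest weight of $G^\sharp$ is $G$.

Define $\pi(Y_0,Y_1,Y_2,Y_3)=(x,w)$ by
\[ x_i=Y_0Y_i+Y_jY_l, \qquad w=\sum_{k=0}^3Y_k^2+4Y_0Y_1Y_2Y_3-2. \]
Comparing the coefficients of $\zeta^3$ and $\zeta^2$ and the values at $\zeta=\pm1$, we find that at $\pi(Y)$,
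\[ \Pi(\zeta)=(\zeta^2-2Y_0Y_1\zeta+Y_0^2+Y_1^2-1)(\zeta^2-2Y_2Y_3\zeta+Y_2^2+Y_3^2-1). \]
If $Y_k=\cos\theta_k$, the roots are $\cos(\theta_0\pm\theta_1)$ and $\cos(\theta_2\pm\theta_3)$. With $K_k=T(Y_k)$, this gives the polynomial identity
\begin{equation}\label{K}
4^{N-1}G^\sharp\circ\pi=1-\sum_kK_k^2+\sum_{k<k'}K_k^2K_{k'}^2+2K_0K_1K_2K_3.
\end{equation}

(a) Let $P$ be a node of type $i$. The right-hand side of~\eqref{K} is $(1-K_0^2)(1-K_i^2)+O(K_j^2+K_l^2)$, so it vanishes to second order along the line $\{(Y_0,P)\}$. For large $Y_0$, in the coordinates $t=\sqrt w$ and $X=x/t$, the map $\pi$ reads
\begin{equation}\label{disp}
t=Y_0+2Y_1Y_2Y_3+O(Y_0^{-1}), \qquad X_i=Y_i+Y_jY_l(1-2Y_i^2)Y_0^{-1}+O(Y_0^{-2}).
\end{equation}
It is a local diffeomorphism there. So $\pi(Y_0,P)$ is a critical point of $G^\sharp$ with value zero, which proves (a).

(b) If $L^\sharp$ were zero, we would have $X_P(t)=P+O(t^{-2})$ for all $P$, contradicting~\eqref{disp}. By~\eqref{K}, $G^\sharp$ is invariant under the group which changes the signs of two of the $x_i$. This group fixes $L^\sharp$, and acts on the three pairs $(\partial_{x_i}G,x_i\partial_wG)$ by three distinct non-trivial characters. Each pair is independent, since only its first member is a function of $(x_i,w)$ alone. Finally, $\partial_wG$ has a different weight.

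(c) Take $(\theta_0,\dots,\theta_3)=(3,1,7,1)\pi/d$. There the $K_k$ vanish and are local coordinates, so~\eqref{K} has a non-degenerate maximum. The roots of $\Pi$ are $\cos(m\pi/d)$ with $m=2,4,6,8$. They are simple and lie in $(-1,1)$, so the $\theta_k$ are locally smooth functions of $(x,w)$. Hence $\pi$ is a local diffeomorphism at this point.
\end{proof}

For $\kappa\in\R\setminus\{0\}$ let $G^\sharp_\kappa=\kappa^dG^\sharp\circ\delta_{1/\kappa}=G+\kappa L^\sharp+\cdots$, and let $G_0^\sharp=G$.

\begin{proposition}\label{rigid}
Let $F$ be a polynomial whose component of highest weight is $G$. Assume that each $\sigma_Pv_P^F(t)$ is non-decreasing for large $t$. Then $F=G_\kappa^\sharp\circ u+\mathrm{const}$ for some $\kappa\in\R$ and $u\in\mathcal U$.
\end{proposition}

\begin{proof}
Let $F^\circ=G^\sharp_\kappa\circ u$. For each node $P$, it has a curve of critical points of value zero along which $w\to+\infty$ and $x/\sqrt w\to P$. So its nodal values vanish for large $t$.

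Suppose that $F-F^\circ$ is not constant, and let $M$ be its component of highest weight $e$, so that $1\leq e<d$. By~\eqref{var} and the monotonicity assumption, $\sigma_PM(P,1)\geq0$ for all $P$. Also $L^\sharp(P,1)=0$, by~\eqref{var} and Lemma~\ref{sharp}\,(a). Hence Proposition~\ref{tree} and Lemma~\ref{sharp}\,(b) give $e\geq d-2$ and $M\in E\oplus\R L^\sharp$.

We use this three times. With $F^\circ=G$, it shows that the component of weight $d-1$ of $F$ has the form $\kappa L^\sharp+a\cdot\partial_xG+(b\cdot x)\partial_wG$. With these $\kappa,a,b$ and with $c=0$, the difference $F-F^\circ$ has weight at most $d-2$, so its component of weight $d-2$ is $c'\partial_wG$ for some $c'$. With $c=c'$, the difference has weight less than $d-2$, so it is constant.
\end{proof}

\subsection{Rescaling and conclusion}

\begin{proof}[Proof of Theorem~\ref{thm2} (ii)]
Assume that smooth functions $g_k$ converge to $g$ in $C^\infty$ on a ball centered at $0$ and have no critical point there.

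\medskip
\textit{1. Normalization.} Call \emph{low part} of a function the sum of the terms of weights $1,\dots,d-1$ in its Taylor series at $0$. In the space of low parts, choose a complement $\Lambda$ of $E$ spanned by weighted homogeneous polynomials.

Consider the map which sends $u\in\mathcal U$ to the $E$-component of the low part of $g\circ u$. It vanishes at the identity. Its derivative there is invertible, because $\dim E=7$ and $g-G$ has only terms of weight at least $d+2$. So there are $u_k\to\mathrm{Id}$ such that the low part of $g_k\circ u_k$ lies in $\Lambda$. Shrinking the ball, we may thus assume that $g_k(0)=0$ and that the low part $\sum_eL_{k,e}$ of $g_k$ lies in $\Lambda$. Here $L_{k,e}$ has weight $e$.

\medskip
\textit{2. The limit polynomial.} The low part tends to zero, and it is non-zero because $\nabla g_k(0)\neq0$. So, for any fixed norm, the numbers
\[ \rho_k=\max_{1\leq e<d}\|L_{k,e}\|^{1/(d-e)} \]
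are positive and tend to zero. By Taylor's formula, in the $C^2$ norm on any compact set,
\begin{equation}\label{taylor}
t^{-d}g_k\circ\delta_t=G+\sum_{e=1}^{d-1}t^{e-d}L_{k,e}+o(1)+O(t),
\end{equation}
where $o(1)$ refers to $k\to\infty$ and is uniform in small $t$, and $O(t)$ is uniform in $k$. Along a subsequence, $F_k=\rho_k^{-d}g_k\circ\delta_{\rho_k}$ therefore converges in $C^2_{\mathrm{loc}}(\R^4)$ to
\[ F=G+L, \qquad L\in\Lambda\setminus\{0\}. \]

\medskip
\textit{3. Transport of the signs.} The sum in~\eqref{taylor} is $O(\rho_k/t)$ for $t\geq\rho_k$. So if $B$ is large and $t_0$ is small, the nodal values of $g_k$ are defined on the whole interval $[B\rho_k,t_0]$ for large $k$. Their derivatives do not vanish, since $g_k$ has no critical point. At $t_0$ these derivatives converge to those of $g$, so by~\eqref{signs} each $\sigma_Pv_P^{g_k}$ is increasing on $[B\rho_k,t_0]$. As $v_P^{F_k}(t)=\rho_k^{-d}v_P^{g_k}(\rho_kt)$, each $\sigma_Pv_P^F$ is non-decreasing on $[B,+\infty)$.

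\medskip
\textit{4. Contradiction.} By Proposition~\ref{rigid}, $F=G^\sharp_\kappa\circ u+\mathrm{const}$. If $\kappa\neq0$, then $F$ has a non-degenerate critical point by Lemma~\ref{sharp}\,(c). Then $F_k$ has a critical point nearby for large $k$, which is excluded. If $\kappa=0$, then $u\neq\mathrm{Id}$ because $L\neq0$. The component of highest weight of $L$ is then $a\cdot\partial_xG+(b\cdot x)\partial_wG$ if $(a,b)\neq0$, and $c\,\partial_wG$ otherwise. It is a non-zero element of $E\cap\Lambda$, which is absurd.
\end{proof}

\appendix

\section{Technical lemmas}

The first two lemmas use the notation of \S\ref{s51}. Call a node \emph{exceptional} if its two odd indices are $1$ and $d-1$.

\begin{lemma}\label{A1}
There is a spanning tree such that every even or odd polynomial $L$ of degree less than $d$, with $\sigma_PL(P)\geq0$ at all nodes, vanishes at all non-exceptional nodes.
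\end{lemma}

\begin{proof}
Let $\mathcal E_i$ be the set of $m\in(\Z/2d\Z)^3$ whose only even coordinate is $m_i$. Since $3$ divides $d$, we can define
\[ \chi(m)=-2\cos\big(2\pi(m_1+m_2+m_3-i)/3\big)\in\{-2,1\}, \quad m\in\mathcal E_i, \]
and $\chi=0$ outside $\mathcal E_1\cup\mathcal E_2\cup\mathcal E_3$.

\medskip
\textit{1. The tree.} Call a vertex or a node \emph{inner} if all its indices are at least $2$. The inner nodes are exactly the $m-e_i$, where $m$ is an inner vertex. For each inner vertex, exactly one of these three nodes has $\chi<0$, and we select it. The remaining vertices and nodes form a connected graph, the union of three faces of the grid, and we select any spanning tree of it. From an inner vertex, the selected edges lead to these faces by decreasing $m_1+m_2+m_3$. So we obtain a spanning tree, and $\sigma=\mathrm{sign}\,\chi$ on inner nodes.

\medskip
\textit{2. A spectral gap.} We claim that
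\begin{equation}\label{gap}
\sum_m\chi(m)e^{\mathrm i\pi k\cdot m/d}=0 \quad\text{for all } k\in\Z^3 \text{ with } |k|_1<4d/3.
\end{equation}
Write the cosine as a sum of two exponentials. For each of them, the sum over $\mathcal E_i$ vanishes unless $k\pm\frac{2d}3(1,1,1)=d\nu$ with $\nu\in\Z^3$. In that case the total contribution is $-d^3\sum_i(-1)^{\nu_j+\nu_l}e^{\mp2\pi\mathrm i\,i/3}$. This is zero if all the $\nu_i$ have the same parity. Otherwise some $\nu_i$ is even, so $|k_i|\geq2d/3$, while $|k_j|,|k_l|\geq d/3$. This proves~\eqref{gap}.

\medskip
\textit{3. Localization.} Consider the non-negative trigonometric polynomial
\[ \psi(\theta)=(1+\sin\theta)^{28}\big(\cos\theta-\cos(\pi/d)\big)^2\prod_{k=0}^{12}\big(\sin\theta+\sin(k\pi/d)\big)^2, \]
of degree $56=d/9$, and write $\psi_m=\psi(\pi m/d)$. Then $\psi_m=0$ for $m=0,\pm1,d$. For $2\leq m\leq d-1$ we have $\psi_m>0$ and $\psi_{-m}\leq\psi_m/10$. Indeed, $\psi_{-m}=0$ if $\min(m,d-m)\leq12$. Otherwise $y=\sin(\pi m/d)\geq26/d$, and
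\[ \psi_{-m}/\psi_m\leq\big((1-y)/(1+y)\big)^{28}\leq e^{-56y}\leq e^{-26/9}<1/10. \]

The function $L(\cos\theta_1,\cos\theta_2,\cos\theta_3)\prod_i\psi(\theta_i)$ has spectrum in $\{|k|_1<4d/3\}$. Apply~\eqref{gap} to it, and group together the points $(\pm m_1,\pm m_2,\pm m_3)$. This gives
\[ \sum_P\lambda_PL(P)=0, \qquad \lambda_P=\sum_{s\in\{\pm1\}^3}\chi(s_1m_1,s_2m_2,s_3m_3)\prod_i\psi_{s_im_i}, \]
where $m$ is the index of the node $P$. If $P$ is not inner, $\lambda_P=0$. If $P$ is inner, $\lambda_P/\prod_i\psi_{m_i}$ differs from $\chi(m)$ by at most $2(1.1^3-1)<1$, so $\sigma_P\lambda_P>0$. Hence $L$ vanishes at the inner nodes. By parity, it also vanishes at the nodes with all indices at most $d-2$. Only the exceptional nodes remain.
\end{proof}

\begin{lemma}\label{A2}
An even or odd polynomial $L$ of degree less than $d$ which vanishes at all non-exceptional nodes vanishes at all nodes. Moreover, the second assertion of Proposition~\ref{tree} holds.
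\end{lemma}

\begin{proof}
Let $U_k$ be the Chebyshev polynomials of the second kind, and let $\mathbf U_k=\prod_iU_{k_i}(X_i)$ for $k\in\{0,\dots,N-1\}^3$. The polynomials $U_k$ and $TU_k$, $0\leq k<N$, have degrees $0,\dots,d-1$. So $L$ can be written uniquely as
\[ L=\sum_k\alpha_k\mathbf U_k+\sum_i\sum_{k:\,k_i\leq N-2}\beta^i_k\,(TU_{N-2-k_i})(X_i)U_{k_j}(X_j)U_{k_l}(X_l)+\sum_i\gamma_i\,(TU_{N-1})(X_i), \]
and the bound on the degree means that
\begin{equation}\label{deg}
\alpha_k=0 \ \text{ if } |k|_1\geq d, \qquad \beta_k^i=0 \ \text{ if } k_j+k_l\geq k_i+2.
\end{equation}
If $L$ has parity $e$, only indices with $|k|_1\equiv e \pmod 2$ occur. We call these admissible.

The nodes of type $i$ form the product set $\{U_{N-1}(X_i)=T(X_j)=T(X_l)=0\}$. The $\mathbf U_k$ with $k_i\leq N-2$ are a basis of the functions on this set. At the zeros of $U_{N-1}$ we have $TU_{N-2-k}=-U_k$. So on this set
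\[ L=\sum_{k:\,k_i\leq N-2}c^i_k\mathbf U_k, \qquad c_k^i=\alpha_k-\beta_k^i. \]

Let $\xi=\cos(\pi/d)$. The polynomial
\[ \frac{T(X)}{X-\xi}=U_{N-1}(X)+2\sum_{k\leq N-2}T_{N-1-k}(\xi)U_k(X)=:\sum_k\tau_kU_k(X) \]
vanishes at all zeros of $T$ except $\xi$, and all the $\tau_k$ are positive. On the nodes of type $1$, $L$ is supported on the two lines $(X_2,X_3)=\pm(\xi,-\xi)$, which are exchanged by $X\mapsto-X$. Hence there are numbers $y_{k_1}$ such that $c^1_k=(-1)^{k_3}y_{k_1}\tau_{k_2}\tau_{k_3}$ for all admissible $k$. So, for a given $k_1$, if $c_k^1$ vanishes for one admissible $k$, it vanishes for all of them.

If $k_1\geq3$, choose an admissible $k$ with $k_2=N-1$ and $k_3\in\{N-2,N-1\}$. Then $c_k^1=0$ by~\eqref{deg}. By symmetry, $c_k^i=0$ whenever $k_i\geq3$. If $k_1\leq2$, choose an admissible $k$ with $k_2=3$ and $k_3\in\{5,6\}$. Then $\beta^1_k=\beta_k^2=0$ by~\eqref{deg}, so $c_k^1=c_k^2=0$. Thus all the $c^1_k$ vanish, and likewise all the $c_k^i$. This proves the first claim.

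Now $\beta_k^i=\alpha_k$ whenever $k_i\leq N-2$, so $L$ is determined by the $\alpha_k$ and the $\gamma_i$. If $\alpha_k\neq0$, then $k_j+k_l\leq k_i+1$ for each $i$. This follows from the second part of~\eqref{deg} if $k_i\leq N-2$, and from the first part if $k_i=N-1$. The only solutions are $k=0$, $k=e_i$ and $k=(1,1,1)$. This leaves one parameter in the even case and seven in the odd case. Each of them is the coefficient of a basis element of degree $d-2$ in the even case, and of degree $d-1$ in the odd case.
\end{proof}

The last lemma is a variant of Milnor's construction of the local conic structure \cite{Mil68}; compare \cite{Kin78}.

\begin{lemma}\label{A3}
Let $g$ be smooth on $(0,t_0]\times S^{n-1}$ and tend to zero as $t\to0$. Assume that $g\,\partial_tg>0$ at every critical point of every $g(t,\cdot)$, and that $\{g(t_0,\cdot)\leq0\}$ is a smooth $(n-1)$-ball. Then $g$ is the first component of a homeomorphism from the cone obtained by adding a point at $t=0$ onto a neighborhood of $0\in\R^n$, which sends this point to $0$.
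\end{lemma}

\begin{proof}
There is a smooth vector field $Z$ with $Zt=1$ and $Zg=\kappa g$, where $\kappa$ is smooth and positive, and $\kappa=1/t$ on $\{g=0\}$. Indeed, near a regular point of $g(t,\cdot)$ we can achieve $\kappa=1/t$. Near a critical point, where $g\neq0$, we take $Z=\partial_t$. A partition of unity glues these choices.

Using the flow of $Z$, we may assume that $Z=\partial_t$, so that $g(t,z)=g(t_0,z)\exp(-\int_t^{t_0}\kappa)$. By the disc theorem, we may also assume that the ball is the hemisphere $\{z_1\leq0\}$. Since $0$ is a regular value of $g(t_0,\cdot)$, the function $u=g/z_1$ is smooth, positive and strictly increasing in $t$. It tends to zero as $t\to0$: off the equator because $g\to0$, and on the equator because $\kappa=1/t$. The convergence is uniform by Dini's theorem. The map $(t,z)\mapsto u(t,z)z$ is the required homeomorphism.
\end{proof}

\end{document}
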